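\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{Quasi-isometric rigidity of the free factor graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grp}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $N\ge 18$, every quasi-isometry of the free factor graph of $F_N$ lies at bounded distance from an element of $\Out(F_N)$. It follows that $\Out(F_N)$ is the full group of quasisymmetries of the space of classes of arational trees. The rank only enters through the connectedness of this space, and both statements hold in every rank $N\ge3$ where it is connected.

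A key point is that one can tell from the coarse geometry of the graph whether a line has bounded combinatorics: this happens exactly when the line admits detours of bounded length. Together with unique duality for arational trees, this turns a quasi-isometry of the graph into a quasi-isometry of $\Out(F_N)$. We then analyse the latter through its effect on cycles of top dimension in the spine of Outer space.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The free factor graph $\FF$ of a free group $F_N$ has one vertex for each conjugacy class of proper free factors, and its edges record inclusions. It is Gromov hyperbolic \cite{BF14}, and it serves as a curve graph for $\Out(F_N)$. Its boundary $\partial\FF$ is a quotient of the space of arational trees \cite{BR15,Ham12}. This description rests on a unique duality theorem for arational trees, which Guirardel and Horbez recast in terms of laminations and extended to free products \cite{GH19}.

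Bestvina and Bridson showed that every automorphism of $\FF$ comes from $\Out(F_N)$ \cite{BB}. In the case of the curve graph much more is known: by a theorem of Rafi and Schleimer \cite{RS11}, the large-scale geometry of the graph already determines the mapping class group. We prove the corresponding statement for free groups.

\begin{thmi}\label{main}
Let $N\ge18$, or more generally let $N\ge3$ be such that $\partial\FF$ is connected. For every $L$ there exists $C$ such that every $(L,L)$-quasi-isometry of $\FF$ lies at distance at most $C$ from a unique element of $\Out(F_N)$.
\end{thmi}

\begin{cori}\label{qs}
Under the same hypothesis, every quasisymmetric homeomorphism of $\partial\FF$, for a visual metric, is induced by an element of $\Out(F_N)$.
\end{cori}

The connectedness of $\partial\FF$ for $N\ge18$ is a theorem of Bestvina, Chaika and Hensel \cite{BCH23}. We do not know whether it holds for $3\le N\le17$, so in these ranks the two statements remain conditional. They fail for $N=2$, where the role of $\FF$ is played by the Farey graph, a quasi-tree.

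\paragraph*{Detours and cobounded lines.}
Fix a vertex $o\in\FF$ and a word metric on $G=\Out(F_N)$. A \emph{$\lambda$-path} is a sequence $(x_j)$ in $G$, indexed by an interval of $\bbZ$, whose steps have length at most $\lambda$, and whose \emph{shadow} $(x_jo)$ is a $(\lambda,\lambda)$-quasi-geodesic of $\FF$. These are the analogues of cobounded Teichm\"uller geodesics. The notion involves the group, and we need to recognize it inside the graph.

Let $D:\bbN\to\bbN$ be a function. A quasi-geodesic $(z_j)_{j\in\bbZ}$ of $\FF$ has \emph{$D$-detours} if for all $j$ and $r$, there is a path of length at most $D(r)$ which avoids the ball $B(z_j,r)$ and joins some $z_{j^-}$ to some $z_{j^+}$, with $j^-<j<j^+$. Quasi-isometries preserve this property, with a controlled change of $D$.

\begin{thmi}\label{detours}
Let $N\ge3$. Every $(\lambda,\lambda)$-quasi-geodesic line with $D$-detours lies at Hausdorff distance at most $\lambda'$ from the shadow of a $\lambda'$-path, where $\lambda'$ only depends on $\lambda$ and $D$.
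\\ Conversely, if $\partial\FF$ is connected, the shadow of a bi-infinite $\lambda$-path has $D$-detours, where $D$ only depends on $\lambda$.
\end{thmi}

The idea of using detours is due to Rafi and Schleimer, who rely on subsurface projections. We use the following fact in their place. Bestvina and Feighn attach to a primitive element the first time at which it contains a long legal segment along a folding path. For elements far from the path, this time is a coarsely Lipschitz function on $\FF$, even over intervals where the path makes no progress in $\FF$.

\paragraph*{From the graph to the group.}
Unique duality implies that a $\lambda$-path is coarsely determined by its shadow (see also \cite{DT18}). Hence a quasi-isometry of $\FF$ induces one of $G$, and Theorem~\ref{main} reduces to the following statement.

\begin{thmi}\label{group}
Let $N\ge3$. For every $L$ there exists $C$ such that every $(L,L)$-quasi-isometry of $\Out(F_N)$ lies at distance at most $C$ from a unique left translation.
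\end{thmi}

At this point Rafi and Schleimer could quote the rigidity theorem for mapping class groups \cite{BKMM12,Ham05}. For $\Out(F_N)$, the published rigidity theorems concern commensurations \cite{FH07,HW20} and measure equivalence \cite{GH21}, so we give a complete proof of Theorem~\ref{group}.

\paragraph*{Cycles of top dimension.}
The spine $K$ of Outer space has dimension $2N-3$. This is also the rank of the group of twists $x_i\mapsto a^{s_i}x_ia^{t_i}$ associated to a basis $(a,x_2,\dots,x_N)$. A quasi-isometry therefore sends an orbit of this group to the support of a locally finite cycle of top dimension. Such supports were used to prove rigidity results in \cite{Mos07,BKS16,Hua17}. Nonpositive curvature is not available here, since the Dehn function of $G$ is exponential \cite{BV12}. We replace it by a contraction of $K$, related to that of \cite{HV96}, whose tracks may be long but have linear diameter.

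Let $K_a\subseteq K$ be the subcomplex where $a$ is an embedded loop. A cycle contained in $K_a$ must contain whole lines of twists, while far from $K_a$ twisting about $a$ is slow (compare \cite{CP12,QR}). By playing these facts against the branching of twist flats, we show that the image of a twist flat lies in $K_a$ as soon as a large ball in it does.

\paragraph*{Random flats.}
To find such a ball, we use the subgroups $\bbZ\times F_2^{2N-4}$ of $G$ studied in \cite{BW24}, and we look at the image of a random flat in one of them. Passing from a quasi-isometry to an invariant measure is in the spirit of \cite{Sha04}. As in \cite{BGH22,GH21}, this yields an invariant free factor or an invariant arational tree. We rule out the second case by a dimension count, which again uses unique duality.

\paragraph*{Organization of the paper.}
Section~\ref{s-back} collects background, and Section~\ref{s-proper} contains the consequence of unique duality that we need. In Section~\ref{s-detours} we prove Theorem~\ref{detours}, and we derive Theorem~\ref{main} and Corollary~\ref{qs} from Theorem~\ref{group}. The remaining sections prove Theorem~\ref{group}. The contraction is built in Section~\ref{s-fill}, cycles are analysed in Section~\ref{s-cycles}, and twist flats in Section~\ref{s-flats}. The two main steps occupy Sections~\ref{s-ball} and~\ref{s-find}, and we conclude in Section~\ref{s-end}.

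\section{Background and notations}\label{s-back}

Throughout, $N\ge3$, $G=\Out(F_N)$ and $n=2N-3$. Free factors are nontrivial and are taken up to conjugacy. A \emph{primitive class} is a free factor of rank one, which we denote by one of its generators. The letters $c,C$ stand for positive constants that may change from line to line. Unless stated otherwise, they only depend on $N$ and on the quasi-isometry constants at hand.

\paragraph*{The spine.}
The vertices of the spine $K$ \cite{CV86} are the marked graphs with no vertex of valence $1$ or $2$, or equivalently their universal covers. They are ordered by collapse of forests, and $K$ is the realization of this poset. An edge of such a tree determines a partition of $\partial F_N$ into two clopen sets. The tree is determined by its set of partitions, and collapses correspond to inclusions of these sets. We use the path metric of the $1$-skeleton, so order-preserving maps are $1$-Lipschitz. The group $G$ acts properly and cocompactly on $K$, and we identify it coarsely with an orbit.

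A \emph{cell} is a pair $(\Gamma,T)$, where $\Gamma$ is a trivalent marked graph and $T$ is a maximal tree. We view it as the $n$-cube spanned by the collapses of $\Gamma$ along subforests of $T$. All chains have coefficients in $\bbZ/2$. A \emph{top cycle} is a possibly infinite simplicial $n$-cycle, which we identify with its support. It is a union of cells. A set of cells is a top cycle if and only if, for each cell $(\Gamma,T)$ and each edge $e\in T$, it contains an even number of cells in each of the following families:
\begin{itemize}
\item[(R1)] the three cells obtained by collapsing $e$, blowing up the resulting vertex of valence $4$, and putting the new edge in the tree;
\item[(R2)] the cells $(\Gamma,T')$ with $T'\supseteq T\setminus e$.
\end{itemize}
By (R2), the graphs occurring in a top cycle have no separating edge. Since $K$ is contractible of dimension $n$, there is no nonzero finite top cycle.

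Let $B$ be a free factor, possibly $F_N$. We denote by $S_B$ the minimal $B$-subtree of a tree $S$, and by $K_B$ the subcomplex spanned by the trees with $gS_B\cap S_B=\emptyset$ for all $g\notin B$. The stabilizer of $B$ acts cocompactly on $K_B$, and every vertex of $K_B$ collapses to a rose in $K_B$. A cell $(\Gamma,T)$ lies in $K_B$ if and only if $H=S_B/B$ embeds in $\Gamma$ and $T\cap H$ is a maximal tree of $H$. If $B$ has rank at least $2$, the map $\pi:S\mapsto S_B$ to the spine $K(B)$ of $B$ preserves the order.

\paragraph*{The free factor graph and arational trees.}
The \emph{shadow} in $\FF$ of a point of Outer space is the bounded set of free factors carried by its proper subgraphs. A tree in the boundary of Outer space is \emph{arational} if every proper free factor acts freely and simplicially on its minimal subtree. We use the following facts, valid for every free group of rank at least $3$.
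\begin{itemize}
\item[(F1)] The graph $\FF$ is hyperbolic. The shadow map is coarsely Lipschitz, and it sends geodesics of the Lipschitz metric to uniform reparametrized quasi-geodesics \cite{BF14}.
\item[(F2)] If a primitive class has length at most $\ell$ in a graph of volume one, its distance to the shadow of this graph is bounded in terms of $\ell$ \cite[Section~3]{BF14}.
\item[(F3)] Assume that a sequence of points of Outer space converges to a tree $S$ in the compactification. Then $S$ is arational if and only if the shadows converge to a point of $\partial\FF$ \cite{BR15,Ham12}.
\item[(F4)] (Unique duality.) Let $\nu\ne0$ be a current which is a limit of multiples of primitive classes. If $\grp{S,\nu}=\grp{S',\nu}=0$ and $S$ is arational, then so is $S'$ \cite{BR15,Ham12,GH19}. Here $\grp{\cdot,\cdot}$ is the continuous pairing of \cite{KL09}.
\item[(F5)] There is an equivariant Borel map assigning a nonempty finite set of proper free factors to each tree in the compactification that is not arational \cite{Rey12,Hor16,BGH22}. For a point of Outer space one takes its embedded loops.
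\end{itemize}

\section{A consequence of unique duality}\label{s-proper}

In this section $G$ can be the outer automorphism group of any free group of rank at least $3$.

\begin{lemma}\label{proper}
Let $(\gamma_i)$ be a sequence in $G$ such that $d(o,\gamma_io)$ is bounded. Let $(S_i)$ be a sequence in compactified Outer space. If both $S_i$ and $\gamma_iS_i$ converge to arational trees, then $(\gamma_i)$ takes finitely many values.
\end{lemma}

\begin{proof}
Otherwise we can assume that the $\gamma_i$ are distinct. We pass to subsequences freely. Let $S_*$ be a Cayley tree, and let $|\cdot|$ be its length function. Choose representatives and scalars such that
\[S_i\to S,\qquad \gamma_iS_i/\kappa_i\to S',\qquad \gamma_i^{\pm1}S_*/\lambda_i^\pm\to T^\pm .\]
The $\lambda^\pm_i$ are bounded below, and $T^\pm$ are not arational by (F3). Among the primitive classes of length at most $2$, there are $w^\pm$ with $|\gamma_i^{\pm1}w^\pm|\to\infty$. Let $\nu^\pm$ be the limit of the currents $\gamma_i^{\pm1}w^\pm/|\gamma_i^{\pm1}w^\pm|$. Invariance and continuity of the pairing give $\grp{T^\pm,\nu^\pm}=0$.

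By (F4) we have $\grp{S,\nu^-}>0$. So $\|w^-\|_{\gamma_iS_i}=\|\gamma_i^{-1}w^-\|_{S_i}$ goes to infinity, and so does $\kappa_i$. Therefore
\[\grp{S',\nu^+}=\lim\frac{\|w^+\|_{S_i}}{\kappa_i|\gamma_iw^+|}=0 .\]
By (F4) the tree $T^+$ is arational, a contradiction.
\end{proof}

\begin{cor}\label{stable}
For every $\lambda$ there is $C$ such that the following holds. Let $(x_j)_{0\le j\le k}$ and $(x'_j)_{0\le j\le k'}$ be $\lambda$-paths with $d(x_0o,x'_0o)\le\lambda$. If the Gromov product of $x_ko$ and $x'_{k'}o$ at $x_0o$ is at least $C$, then $d_G(x_0,x'_0)\le C$.
\end{cor}

\begin{proof}
Take a sequence of counterexamples with $C\to\infty$. Normalize the $i$-th one so that $x_0=1$, and let $\gamma_i=(x'_0)^{-1}$ and $S_i=x_kS_*$. Along a subsequence, the first paths and the $\gamma_i$-translates of the second paths converge pointwise to infinite $\lambda$-paths. Let $\xi,\xi'\in\partial\FF$ be their endpoints. By hyperbolicity, the shadows of $S_i$ converge to $\xi$, and those of $\gamma_iS_i$ to $\xi'$. As $\gamma_i$ is unbounded in $G$, this contradicts (F3) and Lemma~\ref{proper}.
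\end{proof}

\section{Detours in the free factor graph}\label{s-detours}

\subsection{Subwords of distant elements}

Given a marked graph $\Gamma$ and a primitive class $w$, we denote by $w|\Gamma$ the periodic immersed line representing $w$.

\begin{lemma}\label{subword}
There exists $r_0$ with the following property. Let $\Gamma$ be a marked graph of volume one. Let $w,w'$ be primitive classes in a proper free factor $B$ whose distance to the shadow of $\Gamma$ is at least $r_0$.
\\ Then every subpath of length $18N$ of $w|\Gamma$ contains a subpath of length $3$ that also occurs in $w'|\Gamma$, up to orientation.
\end{lemma}

\begin{proof}
Start from the immersion in $\Gamma$ of the core graph of $B$. Attach loops representing a basis of a complement of $B$. We get a homotopy equivalence onto $\Gamma$, which we factor into Stallings folds. We give all intermediate graphs the metric pulled back from $\Gamma$. In each of them the images of the loops $w,w'$ are immersed, because their images in $\Gamma$ are.

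The shadows of these graphs move by bounded steps from $B$ to the shadow of $\Gamma$. So if $r_0$ is large, one of them has a core $\Gamma'$ whose shadow is far from both. Then $w'$ crosses every edge of $\Gamma'$. By (F2) applied to $\Gamma$, every embedded loop of $\Gamma'$ has length more than $9N$.

The graph $\Gamma'$ has at most $3N-3$ natural edges. Lift the given subpath to $w|\Gamma'$. If no piece of length $3$ of this lift lies in one natural edge, then it crosses at least $6N-2$ consecutive natural edges, all shorter than $3$. These contain an embedded loop shorter than $9N$, which is impossible. So some piece of length $3$ lies in a natural edge, and $w'$ crosses it.
\end{proof}

\subsection{Proof of Theorem \ref{detours}}

We recall some properties of folding paths from \cite{BF14}. Any two points of Outer space are joined by a folding path $(\Gamma_t)$, after changing the edge lengths of the first one. We normalize volumes to one and parametrize by arc length. A path in $\Gamma_t$ is \emph{legal} if its image in the final graph is immersed. Each $\Gamma_t$ contains a legal primitive loop of length at most $2$. The map $\Gamma_s\to\Gamma_t$ stretches legal paths by $e^{t-s}$, and $e^{t-s}$ is a bounded cancellation constant for it \cite{BFH97}. Consequently:
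\begin{quote}
$(*)$ if $w|\Gamma_s$ contains a legal segment of length $3$, its middle third survives as a legal segment of length $e^{t-s}$ in $w|\Gamma_t$, for all $t\ge s$.
\end{quote}

\begin{proof}[Proof of Theorem \ref{detours}]
Let $(z_j)$ be a quasi-geodesic with $D$-detours, and let $m$ be large. Let $(\Gamma_t)$ be a folding path whose shadow goes from a point close to $z_{-m}$ to a point close to $z_m$. By (F1), this shadow is a reparametrized quasi-geodesic at Hausdorff distance at most $C_0=C_0(\lambda)$ from $(z_j)_{|j|\le m}$.

We claim that if the shadow of an interval $[t_0,t_1]$ stays within $C_1$ of some $z_j$ with $|j|\le m/2$, then $t_1-t_0$ is bounded in terms of $\lambda$, $D$ and $C_1$.

Choose $r$ much larger than $r_0$, $C_0$ and $C_1$, and take a detour from $z_{j^-}$ to $z_{j^+}$ around $B(z_j,r)$. Its length bounds $|j^\pm-j|$, so $|j^\pm|\le m$ if $m$ is large. As $r$ is large, there are times $t^-<t_0$ and $t^+>t_1$ whose shadows are $C_0$-close to $z_{j^-}$ and $z_{j^+}$. Let $w^-$ be a legal primitive loop of length at most $2$ in $\Gamma_{t^-}$, and let $w^+$ be an embedded loop in $\Gamma_{t^+}$. Extend the detour to $w^-$ and $w^+$, and pick a primitive class in each of its vertices. We get classes
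\[w^-=w_0,\ w_1,\ \dots,\ w_k=w^+,\qquad k\le D(r)+C .\]
Any two consecutive ones lie in a proper free factor at distance at least $r_0$ from the shadow of $[t_0,t_1]$.

Let $s_i=t_0+i\log(18N)$, and assume that $s_k\le t_1$. We show by induction that $w_i|\Gamma_{s_i}$ contains a legal segment of length $3$. This holds for $i=0$, as $w_0$ is legal. If it holds for $i$, then $w_i|\Gamma_{s_{i+1}}$ contains a legal segment of length $18N$ by $(*)$. Lemma~\ref{subword} transfers a piece of length $3$ of this segment to $w_{i+1}$.

By (F2), the class $w^+$ has length more than $3$ in $\Gamma_{s_k}$. So its legal segment of length $3$ fits in one period, and $(*)$ shows that $w^+$ has length at least $e^{t^+-s_k}>1$ in $\Gamma_{t^+}$. This is absurd for an embedded loop. Hence $t_1-t_0\le k\log(18N)$, which proves the claim.

By the claim and (F1), the shadow of the middle part of $(\Gamma_t)$ is a uniform quasi-geodesic, without reparametrization. A loop of length $\eps$ keeps length at most $1$ during a time $\log(1/\eps)$. So by (F2) and the claim, this middle part stays in a uniformly thick part of Outer space, on which $G$ acts properly and cocompactly. Orbit points close to the $\Gamma_t$, for $t\in\bbZ$, thus form a $\lambda'$-path whose shadow follows $(z_j)_{|j|\le m/3}$. Index this path so that $x_0o$ is close to $z_0$. By Corollary~\ref{stable}, the point $x_0$ stays in a finite set as $m\to\infty$. A pointwise limit is the required bi-infinite path.

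We now prove the converse. Fix $r$. By hyperbolicity, all sequences converging to a given point of $\partial\FF$ eventually lie in the same component of $\FF\setminus B(o,r)$, and this component is a locally constant function on $\partial\FF$. If $\partial\FF$ is connected, it is constant. So there is $m=m(\lambda,r)$ such that for every bi-infinite $\lambda$-path with $x_0=1$, the points $x_{-m}o$ and $x_mo$ are joined outside $B(o,r)$. There are finitely many possibilities for the pair $(x_{-m},x_m)$, which gives the bound $D(r)$.
\end{proof}

\subsection{From the graph to the group}

A pair $(x,\xi)\in G\times\partial\FF$ is \emph{$\lambda$-cobounded} if some $\lambda$-path starts at $x$ and has its shadow converging to $\xi$. By Corollary~\ref{stable}, if $(x,\xi)$ and $(x',\xi)$ are $\lambda$-cobounded and $d(xo,x'o)\le\lambda$, then $d_G(x,x')$ is bounded in terms of $\lambda$. Moving $x$ by a bounded amount only changes $\lambda$ by a bounded amount.

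\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{group}]
Let $\varphi$ be an $(L,L)$-quasi-isometry of $\FF$, extended to the boundary. Assume that $(x,\xi)$ and $(x,\eta)$ are $\lambda$-cobounded, and that the Gromov product of $\xi$ and $\eta$ at $xo$ is at most $\lambda$. The two rays then form a bi-infinite path with controlled constants. Its shadow has detours by Theorem~\ref{detours}, hence so does its image under $\varphi$. By Theorem~\ref{detours} again:
\begin{quote}
$(**)$ there is $y\in G$ with $d(yo,\varphi(xo))\le\lambda'$ such that $(y,\varphi\xi)$ and $(y,\varphi\eta)$ are $\lambda'$-cobounded, where $\lambda'=\lambda'(\lambda,L)$.
\end{quote}
Let $\xi^\pm$ be the fixed points of some loxodromic element of $G$. We define $f(x)$ as a point $y$ given by $(**)$ for $x$, $x\xi^-$ and $x\xi^+$.

If $(x,\xi)$ is $\lambda$-cobounded, then $(f(x),\varphi\xi)$ is $\lambda''$-cobounded, with $\lambda''=\lambda''(\lambda,L)$. Indeed, $\xi$ has bounded Gromov product at $xo$ with one of the points $x\xi^\pm$. The point $y$ given by $(**)$ for this pair is close to $f(x)$ by Corollary~\ref{stable}.

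Let $x'$ be adjacent to $x$. Both $(f(x),\varphi(x\xi^+))$ and $(f(x'),\varphi(x\xi^+))$ are uniformly cobounded, and $f(x)o$ is close to $f(x')o$. So $f$ is coarsely Lipschitz. Let $\bar f$ be the map associated to a coarse inverse of $\varphi$. The pair $(\bar ff(x),x\xi^+)$ is uniformly cobounded, and $\bar ff(x)o$ is close to $xo$. So $\bar ff$ is close to the identity, and likewise for $f\bar f$. Thus $f$ is a quasi-isometry whose constants only depend on $L$.

By Theorem~\ref{group}, the map $f$ is close to some $\gamma\in G$. Then $\varphi(xo)$ is close to $\gamma xo$ for all $x$, so $\varphi$ is close to $\gamma$. Finally, if $\gamma$ moves all vertices of $\FF$ by a bounded amount, then $(\gamma x,x\xi^+)$ is uniformly cobounded for all $x$. So $d_G(\gamma x,x)$ is bounded, and $\gamma=1$ by Theorem~\ref{group}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qs}]
A quasisymmetry of a connected space is a power quasisymmetry \cite{TV80}. Every vertex of $\FF$ is close to a translate of a fixed quasi-geodesic line, so $\FF$ is visual. Hence power quasisymmetries of $\partial\FF$ are induced by quasi-isometries of $\FF$ \cite{BS00}.
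\end{proof}

\section{Filling cycles in the spine}\label{s-fill}

\subsection{A contraction by $1$-Lipschitz maps}

\begin{prop}\label{contraction}
Let $B$ be a free factor, let $R\in K_B$ be a rose, and let $X\subseteq K$ be a finite subcomplex. There are order-preserving maps $\rho_0,\dots,\rho_m:X\to K$ such that $\rho_0$ is constant equal to $R$, the map $\rho_m$ is the inclusion, and consecutive maps are comparable. In addition, for every vertex $S\in X$:
\begin{enumerate}
\item[(i)] $d(\rho_t(S),R)\le d(S,R)$;
\item[(ii)] if $S\in K_B$, then $\rho_t(S)\in K_B$. If moreover $B$ has rank at least $3$, the shadow of $\rho_t(S)_B$ in the free factor graph of $B$ is uniformly close to a geodesic joining the shadows of $R_B$ and $S_B$.
\end{enumerate}
\end{prop}

The idea is to fold $R$ onto all the trees $S$ at once, in an order that does not depend on $S$.

\begin{proof}
Enlarge $X$ so that it contains a geodesic from $R$ to each of its original vertices. View $R$ as the Cayley tree of a basis $(x_1,\dots,x_N)$ with $B=\grp{x_1,\dots,x_r}$. For $S\in X$, let $p_S\in S$ be the center of the three ends $x_1^{-\infty},x_1^{+\infty},x_2^{+\infty}$. Map $R$ to $S$ by sending each vertex $g$ to $gp_S$ and each edge to a geodesic. Subdivide $R$ so that this map sends edges to edges. The small edges of this subdivision are pairs $(e,s)$, where $e$ is an edge of $R$ whose image crosses the edge $s$ of $S$.

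Let $Z(s)$ be the finite set of edges $e$ whose image crosses $s$. The point $gp_S$ lies on the side of $s$ that contains at least two of the three translated ends. So $Z(s)$ only depends on the partition of $\partial F_N$ defined by $s$.

Consider all triples $(s,e,e')$, where $s$ is a partition occurring in $X$, and $e,e'$ are distinct edges of $Z(s)$ with no edge of $Z(s)$ between them. The vertices between $e$ and $e'$ are sent to one side $U\subseteq\partial F_N$ of $s$. There are finitely many orbits of triples, and $F_N$ acts freely on the pairs $\{e,e'\}$. So we can enumerate these orbits in such a way that the distance between $e$ and $e'$ is nondecreasing, and that for a given pair $\{e,e'\}$ smaller sides $U$ come first.

Fix $S$, and start from the subdivided tree $S_0=R$. At step $t$, if the $t$-th triple $(s,e,e')$ involves an edge $s$ of $S$, we equivariantly identify the small edges $(e,s)$ and $(e',s)$. This is either trivial or a Stallings fold. Indeed, the segment between these small edges is mapped to a loop on the side $U$ of $s$. This loop is a concatenation of excursions. Each excursion begins and ends with the two small edges of a triple whose edges lie between $e$ and $e'$ inclusive, and whose side is strictly smaller than $U$. These triples were treated earlier, so $(e,s)$ and $(e',s)$ already share an endpoint.

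We obtain trees $S_t$ with maps $R\to S_t\to S$, and the last one is $S$. An edge of $S_t$ above $s$ is a class $Z'\subseteq Z(s)$ for the equivalence relation generated by the first $t$ orbits of triples. It separates two ends if and only if the line joining them in $R$ crosses $Z'$ an odd number of times. So the partitions lying above $s$ only depend on $s$ and $t$, and not on $S$. It follows that sending $S$ to the minimal subtree of $S_t$ is order-preserving.

Performing half of the next fold gives a tree whose partitions are those of $S_t$ together with those of $S_{t+1}$. This is again order-preserving in $S$. By interleaving these two families we get the maps $\rho_t$. They all fix $R$, which gives (i).

For (ii), note that $p_S\in S_B$, so $R_B$ is mapped into $S_B$. The image of $R_B$ in an intermediate tree is a $B$-invariant subtree that maps into $S_B$. So it is disjoint from its translates if $S_B$ is. Now perform the folds continuously, and pull back the metric of $S$. All maps are $1$-Lipschitz, and $x_1$ has constant translation length because $p_S$ lies on its axis. Hence the minimal $B$-subtrees describe a reparametrized Lipschitz geodesic, and (F1) applies.
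\end{proof}

Comparable order-preserving maps are simplicially homotopic, so we get the following.

\begin{cor}\label{fill}
Every finite reduced cycle in $K_B$, of diameter $D$ for the metric of $K$, bounds a chain in $K_B$ contained in its $(D+2)$-neighbourhood. \qed
\end{cor}

\subsection{Quasi-flats}

A \emph{quasi-flat} is a quasi-isometric embedding $q$ of $\bbR^n$, or of $\bbZ^n$, into $K$. The next lemma is standard; compare \cite{BKS16}.

\begin{lemma}\label{support}
To each quasi-flat $q$ is associated a top cycle $z(q)$ at Hausdorff distance at most $C$ from its image. If two quasi-flats are uniformly close on a ball $B(m,\rho)$, possibly after an affine change of coordinates, then their cycles coincide on $B(q(m),\rho/C-C)$.
\end{lemma}

\begin{proof}
By uniform contractibility, $q$ is uniformly close to a chain map. Let $z(q)$ be the image of the fundamental cycle. Two nearby chain maps are homotopic by a bounded homotopy, and $K$ has no $(n+1)$-chain. This shows that $z(q)$ is well defined, and gives the second assertion. A coarse inverse of $q$ yields a chain map from a neighbourhood of its image to $\bbR^n$. For the same reason, it sends $z(q)$ to the fundamental cycle. So $z(q)$ is coarsely dense in the image.
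\end{proof}

\subsection{Top cycles escape at linear speed}

\begin{lemma}\label{escape}
Let $Y_0\subseteq\dots\subseteq Y_n$ be nonempty subcomplexes of $K$. Assume that for $j<n$, every reduced $j$-cycle of diameter $D$ in $Y_j$ bounds a chain in $Y_{j+1}$ contained in its $(D+2)$-neighbourhood. Let $z$ be a top cycle, and let $\sigma$ be an $n$-simplex of $z$ not contained in $Y_n$.
\\ Then $\sigma$ lies in an infinite connected subcomplex of $z$ all of whose vertices $x$ satisfy
\[d(\sigma,x)\le C\,(d(x,Y_0)+1).\]
\end{lemma}

\begin{proof}
Send each vertex to a nearest point of $Y_0$. By induction on $j$, extend this to a chain map $r$ sending $j$-chains into $Y_j$. Using Corollary~\ref{fill}, build a chain homotopy $h$ between $r$ and the identity. For each simplex $\tau$, the chains $r(\tau)$ and $h(\tau)$ lie within $C_1(d(\tau,Y_0)+1)$ of $\tau$.

Consider the $n$-simplices $\sigma'$ of $z$ with $d(\sigma,\sigma')\le C_1(d(\sigma',Y_0)+2)$. Let $J$ be the component of $\sigma$ in this set, for adjacency along faces of codimension one. If $J$ is finite, then $J=r(J)+h(\partial J)$. As $\sigma\notin r(J)$, we have $\sigma\in h(\tau)$ for some $\tau\in\partial J$. Since $z$ is a cycle, $\tau$ is a face of a simplex $\sigma'\in z\setminus J$. But then $\sigma'$ satisfies the above inequality, contradicting the definition of $J$.
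\end{proof}

By Corollary~\ref{fill} we can take $Y_j=K_B$ for all $j$. This gives the following.

\begin{cor}\label{morse}
If $q$ is a quasi-flat and $d(q(m),K_B)=o(|m|)$, then $z(q)\subseteq K_B$. \qed
\end{cor}

\section{Top cycles and free factors}\label{s-cycles}

Let $B$ be a proper free factor, let $\sigma=(\Gamma,T)$ be a cell of $K_B$, and let $H\subseteq\Gamma$ be the core graph of $B$. The \emph{valence} of $\sigma$ is the number $k\le2N-2$ of half-edges attached to $H$. Cells of a top cycle have no separating edge, so their valence is at least $2$.

Collapsing $H$ gives a free splitting $\hat S$ with a vertex fixed by $B$. We choose half-edges $\eps_1,\dots,\eps_k$ representing the $B$-orbits at this vertex. The cell $\sigma$ is recovered from $\hat S$ and from the forest $T\setminus H$ by three choices: a $B$-tree, a point $p_i$ of this tree where $\eps_i$ is attached, and a maximal tree of $H$.

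\subsection{Twisting}

Let $w\in F_N$ be nontrivial, and let $S$ be a vertex of $K$, with edges of length one. Identify the axis of $w$ affinely with $\bbR$, so that $w$ acts by $t\mapsto t+1$. For $\xi\in\partial F_N\setminus\{w^{\pm\infty}\}$, let $\tau_S^w(\xi)$ be the projection of $\xi$ to this axis. The function $\tau^w_S$ is defined up to an additive constant. Writing $\|u\|=\sup u-\inf u$, we let
\[\delta^w(S,S')=\|\tau^w_S-\tau^w_{S'}\|.\]

\begin{lemma}\label{slow}
We have $\delta^w\le d$. In addition, for every $\eps>0$ there is $C$ such that if $a$ is primitive, and $S,S'$ are joined by a path of length $\ell$ at distance at least $C$ from $K_a$, then $\delta^a(S,S')\le\eps\ell+2$.
\end{lemma}

\begin{proof}
A collapse is monotone on the axis and commutes with $w$ and with projections. So it preserves the condition $\tau(\xi)-\tau(\eta)\in[j,j+1]$ for $j\in\bbZ$. This gives the first assertion.

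A collapse sends a segment of length $l$ to a segment of length $l'$, with $l+1\le(n+1)(l'+1)$. Assume that $\|a\|_S\ge(2N)^m$ and $d(S,S')\le m$. Then $\tau_S(\xi)-\tau_S(\eta)\ge1$ implies $\tau_{S'}(\xi)>\tau_{S'}(\eta)$. Applying this to the pairs $(a^j\xi,\eta)$ gives $\delta^a(S,S')\le2$. Finally $\|a\|_S$ goes to infinity with $d(S,K_a)$, because there are finitely many $G$-orbits of pairs $(S,a)$ with $\|a\|_S$ bounded. It remains to cut the path into pieces of length $m\ge2/\eps$.
\end{proof}

\subsection{Factors of rank one}

Let $B=\grp a$, and write $\tau=\tau^a$. We denote by $\Pi(\sigma)$ the set of cells having the same splitting $\hat S$ and the same forest $T\setminus H$ as $\sigma$. The group of twists of $\hat S$ is a subgroup $\Tw(\sigma)\simeq\bbZ^k/\bbZ(1,\dots,1)$ of $G$. It acts on $\Pi(\sigma)$ with finitely many orbits, a vector $v$ replacing each $p_i$ by $a^{v_i}p_i$. Let the \emph{block} $W_i$ be the set of ends lying beyond some $a^j\eps_i$. For a tree $S$ in a cell of $\Pi(\sigma)$ we have, up to a constant,
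\begin{equation}\label{step}
\tau_{vS}-\tau_S=\sum_iv_i\mathbf 1_{W_i}.
\end{equation}
In particular, $\Pi(\sigma)$ is a uniformly quasi-isometrically embedded copy of $\bbZ^{k-1}$.

A \emph{gallery} in $\Pi(\sigma)$ is a sequence of cells related by two kinds of moves. The first changes the edge of the loop $H$ which is not in $T$. The second exchanges two attaching points joined by an edge of $T\cap H$. Any two cells of $\Pi(\sigma)$ are joined by a gallery. From $\sigma$ to $v\sigma$ we always choose a gallery that follows the straight segment $[0,v]$ at bounded distance.

\begin{lemma}\label{exit}
Assume that a top cycle $z$ contains exactly one of two consecutive cells of a gallery in $\Pi(\sigma)$. Then $z$ contains a cell $\sigma'$ adjacent to them such that either $\sigma'\not\subseteq K_a$, or $\sigma'$ has valence $k-1$ and $\Tw(\sigma')\subseteq\Tw(\sigma)$. If $k=2$, the first case occurs.
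\end{lemma}

\begin{proof}
For the first move, the two cells are the only members of a family (R2) that lie in $K_a$. For the second move, they belong to a family (R1). In its third member, the two half-edges meet outside $H$ and are joined to $H$ by a single edge. Its twists are the vectors $v$ that take the same value on these two half-edges.
\end{proof}

\begin{lemma}\label{block}
Let $I$ be a nonempty proper subset of $\{1,\dots,k\}$. The twist $h\in G$ given by the vector $\mathbf 1_I$ only depends on $a$ and on the set $W=\bigcup_{i\in I}W_i$.
\end{lemma}

\begin{proof}
Blow up the vertex of $\hat S$ fixed by $a$ into an edge with stabilizer $\grp a$, separating the half-edges in $I$ from the others. Collapse all other edges. Then $h$ is the Dehn twist about the resulting minimal one-edge splitting. The translation length of $g$ in this splitting is the number of $\grp g$-orbits of translates of $W$ separating $g^{-\infty}$ from $g^{+\infty}$. So $W$ determines the splitting \cite{CM87}, and hence $h^{\pm1}$. The sign is determined by \eqref{step}.
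\end{proof}

\subsection{Factors of higher rank}

Now let $B$ have rank at least $2$. Let $z\subseteq K_B$ be a top cycle, let $k$ be the smallest valence of its cells, and fix the splitting $\hat S$ and the forest coming from a cell of valence $k$.

Let $\beta$ be a cell of $K(B)$, with trivalent tree $S_\beta$, and let $e_1,\dots,e_k$ be edges of $S_\beta$. A cell has \emph{type} $(\beta;e_1,\dots,e_k)$ if it is obtained by taking $p_i\in e_i$, with a maximal tree of $H$ that omits one piece of each edge omitted by $\beta$. There are boundedly many cells of each type, at bounded distance from each other.

Let $E(B)$ be the space of locally constant functions $\partial B\to\bbZ/2$, modulo constants. For every tree in $K(B)$, it is generated by the edges, with one relation for each vertex: the sum of the incident edges vanishes.

\begin{lemma}\label{base}
The coefficient of $z$ on a cell only depends on its type. It extends to a $k$-linear form $y(\beta;\cdot)$ on $E(B)$. For every $u\in E(B)^k$, the function $\beta\mapsto y(\beta;u)$ is a top cycle of $K(B)$.
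\end{lemma}

\begin{proof}
Two cells that omit different pieces of one subdivided edge are the only members of a family (R2) in $K_B$. Exchanging two adjacent attaching points on an edge is governed by a family (R1) whose third member has valence $k-1$. So the coefficient only depends on the type.

We can therefore assume that $p_i$ is joined to a given endpoint of $e_i$ by an edge of the maximal tree. The family (R1) for this edge puts $p_i$ on each of the three edges at this endpoint. This is the vertex relation in the $i$-th variable.

Let $e$ be an edge in the maximal tree of $\beta$. The relation (R2) for a piece of $e$ gives (R2) for $y(\cdot\,;e_1,\dots,e_k)$. If no $e_i$ lies above $e$, the relation (R1) for $e$ gives (R1) for $y(\cdot\,;e_1,\dots,e_k)$. This is enough, since the edges that do not lie above $e$ generate $E(B)$.
\end{proof}

We call $y(\cdot\,;u)$ a \emph{base cycle} of $z$. Under a Whitehead move, an edge either persists, or is the sum in $E(B)$ of two adjacent edges that persist. Moving an attaching point to an adjacent edge moves the cell by a bounded amount. By multilinearity we get the following lifting property.

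\begin{lemma}\label{lift}
Let $\sigma$ have type $(\beta;e_1,\dots,e_k)$. If $y(\beta';e_1,\dots,e_k)\ne0$, then $z$ contains a cell above $\beta'$ at distance at most $C\,d(\beta,\beta')+C$ from $\sigma$. \qed
\end{lemma}

\section{Standard flats and products of trees}\label{s-flats}

Let $(a,x_2,\dots,x_N)$ be a basis, let $R$ be its rose, and let $\calh=\{x_2^{\pm1},\dots,x_N^{\pm1}\}$. The group $A=\bbZ^\calh/\bbZ\simeq\bbZ^n$ embeds in $G$ as the group of twists
\[a\mapsto a,\qquad x\mapsto a^{v(x)}\,x\,a^{-v(x^{-1})}\quad(x\in\calh).\]
The orbit $F=A\cdot R$ is a \emph{standard flat with axis $a$}. It is the set of roses of $\Pi(\sigma)$, for a cell $\sigma$ of valence $2N-2$. Every rose of $K_a$ lies on such a flat. A hyperplane $\{v(x)-v(x')=\mathrm{const}\}$ of $F$ is \emph{branching} if $x'\ne x^{\pm1}$.

\begin{lemma}\label{branch}
Along every branching hyperplane, $F$ meets another standard flat $F'$ with axis $a$, and $F\cup F'$ is uniformly quasi-isometric to the union of two transverse hyperplanes of $\bbR^{n+1}$. Any two standard flats with axis $a$ are connected by a chain of such pairs.
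\end{lemma}

\begin{proof}
By symmetry, assume that the hyperplane is $\{v(x_2^{-1})=v(x_3)\}$. Its twists are also twists for the basis in which $x_2$ is replaced by $x_2x_3$. Let $F'$ be the flat of this basis. By \eqref{step}, the map $S\mapsto\tau_S$ is affine and injective on $F$ and on $F'$. The function $\tau(x_3^{-1}a^\infty)-\tau(x_3^{-1}x_2^{-1}a^\infty)$ is constant on $F$, and on $F'$ it is a coordinate transverse to the hyperplane. Together with Lemma~\ref{slow}, this proves the first assertion. The second holds because the stabilizer of $a$ is generated by $A$, inversions, and Nielsen moves on $x_2,\dots,x_N$.
\end{proof}

A \emph{bent flat} is either a standard flat, or the union of a half of $F$ and a half of $F'$ along their common hyperplane. With their piecewise affine parametrizations, bent flats are uniform quasi-flats.

Let $b=x_2$, let $\bar a=bab^{-1}$, and let $V=\grp{a,\bar a}$. The automorphisms
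\[a\mapsto a,\qquad b\mapsto ba^t,\qquad x_j\mapsto w_j^{-1}x_jw'_j\quad(j\ge3,\ \ w_j,w'_j\in V)\]
form a subgroup $P=\bbZ\times V^{n-1}$ of $G$. It fixes $a$, and it contains $A=\bbZ\times\grp a^{n-1}$. We call the factor $\bbZ$ \emph{vertical}. Since $b$ can be any element of $\calh$, each coordinate direction of $\bbZ^\calh$ is vertical for one such product.

\begin{lemma}\label{product}
The subgroup $P$ is undistorted in $G$.
\end{lemma}

\begin{proof}
Let $j\ge3$. Send a tree $S$ to its minimal $\grp{a,b}$-subtree, pointed at the projection of $x_j^{\pm1}a^\infty$. This is an order-preserving map to the spine on which $\Aut(F_2)$ acts properly and cocompactly. On $P$ it induces the projection to the corresponding factor $\bbZ\times V\subseteq\Aut(F_2)$. Up to finite index, $\Aut(F_2)$ is the mapping class group of the twice-punctured torus, and $\bbZ\times V$ is the stabilizer of a curve. It is therefore undistorted \cite{MM00}.
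\end{proof}

Given a partition $\calp$ of $\calh$, let $A_\calp\subseteq A$ be the subgroup of vectors that are constant on each part. Given $J\subseteq\{2,\dots,N\}$, let $A_J$ be the subgroup of vectors that are constant on $\{x_j^{\pm1}\}_{j\in J}$.

\begin{lemma}\label{fixed}
The stabilizer in $A$ of a primitive class is of the form $A_\calp$. The primitive classes fixed by $A_J$ are those contained in $\grp{a,x_j\ (j\in J)}$. The only primitive class fixed by a branching hyperplane of $A$ is $a$.
\end{lemma}

\begin{proof}
Write a class other than $a$ as a cyclic word $y_1a^{m_1}y_2a^{m_2}\cdots$ with $y_j\in\calh$. The twist $v$ adds $v(y_{j+1})-v(y_j^{-1})$ to $m_j$, and creates no cancellation. This proves the first assertion. It also shows that every class fixed by $A_J$ lies in $\grp{a,x_j\ (j\in J)}$ or becomes trivial when $a$ is deleted. Likewise, every class fixed by a branching hyperplane becomes trivial when $a$ is deleted. A primitive element in the normal closure of $a$ has the same normal closure as $a$, because $F_{N-1}$ is Hopfian. So it is conjugate to $a^{\pm1}$ by a theorem of Magnus \cite[Section~II.5]{LS77}.
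\end{proof}

\section{From a ball to a whole flat}\label{s-ball}

From now on, $f$ is an $(L,L)$-quasi-isometry of $K$. The goal of this section is the following.

\begin{prop}\label{spread}
There exists $R_0$ such that the following holds for every bent flat $Q$ and every primitive class $a$. If all cells of $z(fQ)$ in some ball of radius $R_0$ centered on $z(fQ)$ lie in $K_a$, then $z(fQ)\subseteq K_a$.
\end{prop}

\begin{cor}\label{spread2}
If $z(fF)\subseteq K_{a'}$ for some standard flat $F$ with axis $a$, then $f(K_a)$ lies in the $C$-neighbourhood of $K_{a'}$.
\end{cor}

\begin{proof}
By Lemma~\ref{support} and Proposition~\ref{spread}, the hypothesis passes from a bent flat to any bent flat sharing a half-space with it. By Lemma~\ref{branch} it holds for all standard flats with axis $a$.
\end{proof}

\subsection{Rescaled limits}

Let $(q_i)$ be a sequence of uniform quasi-flats, let $z_i=z(q_i)$, and let $R_i\to\infty$. All limits, and all statements about the index $i$, are understood along a fixed nonprincipal ultrafilter. A sequence of cells $\sigma_i\subseteq z_i$ \emph{converges} to $p\in\bbR^n$ if $d(\sigma_i,q_i(R_ip))=o(R_i)$. Let $U\subseteq\bbR^n$ be the closed set of limits of cells not contained in $K_a$, and let $O$ be its complement. The formula
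\[\delta(p,p')=\lim\delta^a\big(q_i(R_ip),q_i(R_ip')\big)/R_i\]
defines a Lipschitz pseudo-metric on $\bbR^n$. A \emph{$\delta$-class} is a class of the relation $\delta(p,p')=0$.

\begin{lemma}\label{finite}
The set $U$ is the closure of an open set, and it meets at most $C$ $\delta$-classes.
\end{lemma}

\begin{proof}
Let $\Delta(p)=\lim d(q_i(R_ip),K_a)/R_i$. The open set $\{\Delta>0\}$ is contained in $U$, and each of its components lies in one $\delta$-class by Lemma~\ref{slow}.

Let $p\in U$ and $0<\eps<\rho$. By Lemma~\ref{escape}, the spheres of radii $\eps$ and $\rho$ about $p$ are joined by a continuum which lies between them, and on which $\Delta(p')\ge c|p'-p|$. For fixed $\eps$, these continua lie in finitely many components of $\{\Delta>0\}$, since $\Delta$ is Lipschitz. So some component comes $\eps$-close to $p$ and contains a ball of radius $c\rho$ inside $B(0,2\rho)$, for all large $\rho$. By a volume count, at most $C$ components have the latter property. The set $U$ is the union of their closures.
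\end{proof}

\subsection{A frontier produces many lines of twists}

Let $h=(h_i)$ be a sequence in $G$, and let $\eta>0$. We denote by $E(h,\eta)$ the closed set of limits of cells $\sigma_i\subseteq z_i\cap K_a$ of valence $2$, with $\Tw(\sigma_i)=\grp{h_i}$, such that the gallery from $\sigma_i$ to $h_i^{\lfloor\eta R_i\rfloor}\sigma_i$ lies in $z_i$.

\begin{lemma}\label{frontier}
If $U$ and $O$ are nonempty, then some $E(h,\eta)$ has positive Lebesgue measure.
\end{lemma}

\begin{proof}
Let $\Sigma_k\subseteq O$ be the set of points of $O$ that are limits of cells of valence at most $k$. We have $\Sigma_1=\emptyset$ and $\Sigma_{2N-2}=O$. Let $k$ be minimal such that $\overline{\Sigma_k}$ contains a nonempty open subset of $\partial O$. By minimality and Lemma~\ref{finite}, there is a ball $\mathcal B$ centered on $\partial O$ such that
\[\mathcal B\cap\partial O\subseteq\overline{\Sigma_k},\qquad \mathcal B\cap\Sigma_{k-1}=\emptyset,\qquad \delta=0\text{ on }\mathcal B\cap U .\]
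Let $\mathcal B'$ be the concentric ball of half the radius. Choose $\eta$ so small that galleries starting in $\mathcal B'$, for twists of norm at most $6\eta R_i$, stay well inside $\mathcal B$.

\emph{Extending twists.} Let $p\in\Sigma_k\cap\mathcal B'$ be a limit of cells $\sigma_i$ of valence $k$, and let $v\in\bbR^k/\bbR$ have norm at most $6\eta$. Assume that the gallery from $\sigma_i$ to $\lfloor R_iv\rfloor\sigma_i$ leaves $z_i$. By Lemma~\ref{exit} and the choice of $\mathcal B$, the place where it first does so converges to a point of $\mathcal B\cap U$. This point corresponds to a vector $tv$ with $t>0$, because $p\notin U$. As $\delta$ vanishes on $\mathcal B\cap U$, formula \eqref{step} shows that $tv$ does not depend on $v$. So galleries from $\sigma_i$ leave $z_i$ in at most one direction.

Let $l=\min(k-1,2)$. Choose $l$ strictly nested nonempty proper subsets $I_j$ of $\{1,\dots,k\}$. Up to replacing them by their complements, the cone spanned by the $\mathbf 1_{I_j}$ avoids the exceptional direction. For $t\in[0,3\eta]^l$, twisting $\sigma_i$ by $\lfloor R_i\sum t_j\mathbf 1_{I_j}\rfloor$ thus gives cells of $z_i$. Let $\Phi_p(t)$ be their limit.

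\emph{Separation.} Let $\eps\ll\eta$. Assume that $p,p'$ are both $\eps$-close to $\mathcal B'\cap\partial O$, that $t,t'\in[\eta,2\eta]^l$, and that $|\Phi_p(t)-\Phi_{p'}(t')|\le\eps$. We have $\delta(p,p')\le C\eps$. So by \eqref{step}, the two step functions on $\partial F_N$ given by $t$ and $t'$ differ by a function of oscillation at most $C\eps$. Distinct values of these step functions are at least $\eta$ apart. Therefore they have the same level sets, in the same order, and $|t-t'|\le C\eps$. By Lemma~\ref{block}, the twists used at $p$ and at $p'$ are the same elements of $G$. As these are isometries of $K$, we get $|p-p'|\le C\eps$.

\emph{Counting.} By Lemma~\ref{finite}, the ball $\mathcal B'$ contains open subsets of both $O$ and $U$. So $\mathcal B'\cap\partial O$ projects onto a set with nonempty interior in some hyperplane. Hence it contains at least $c\eps^{1-n}$ points that are $\eps$-separated, where $c$ is now independent of $\eps$. Approximate them by points $p\in\Sigma_k$. By the previous step, at least $c\eps^{1-n-l}$ of the points $\Phi_p(t)$, with $t\in[\eta,2\eta]^l$, are $\eps$-separated. They lie in a bounded subset of $\bbR^n$, so $l=1$ and $k=2$.

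Finally, if $p$ and $p'$ use different sequences of twists, then $\delta(\Phi_p(\eta),\Phi_{p'}(\eta))\ge\eta/2$ once $\eps$ is small, by Lemma~\ref{block}. So only finitely many sequences $h$ occur. For one of them, $E(h,\eta)\cap\overline{\mathcal B}$ contains $c\eps^{-n}$ points that are $\eps$-separated, for arbitrarily small $\eps$. A compact set with this property has positive measure.
\end{proof}

\subsection{Lines of valence two cannot cross branching hyperplanes}

\begin{proof}[Proof of Proposition \ref{spread}]
Assume that the proposition fails. After translating by elements of $G$, we get a fixed $a$, bent flats $Q_i$ and quasi-flats $q_i=\gamma_ifQ_i$, such that the nearest cell of $z_i$ outside $K_a$ lies at distance $R_i\to\infty$ from $q_i(0)$. Then $U$ and $O$ are nonempty. Let $E=E(h,\eta)$ be given by Lemma~\ref{frontier}.

For $t\in[0,\eta]$, the isometries $h_i^{\lfloor tR_i\rfloor}$ define uniformly bi-Lipschitz maps $\Phi_t:E\to\bbR^n$. The curves $t\mapsto\Phi_t(p)$ are also uniformly bi-Lipschitz. Choose one end in each of the two blocks of $h_i$. The difference of their $\tau$-coordinates, centered at $q_i(0)$ and rescaled, converges to a Lipschitz function $\chi:\bbR^n\to\bbR$. It is constant on $\delta$-classes, and $\chi(\Phi_tp)=\chi(p)+t$.

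Let $p_0$ be a density point of $E$ at which $\chi$ is differentiable, and which is not on the limit of the bending hyperplanes. Then $d\chi(p_0)\ne0$. Near $p_0$, the flat $Q_i$ coincides with a standard flat. The linear forms $v(x)-v(x')$ of its branching hyperplanes are the edges of a graph on $\calh$. Since $N\ge3$, this graph stays connected when one edge is removed. So the forms that are not proportional to $d\chi(p_0)$ span the dual of $\bbR^n$.

Let $\rho$ be small. It follows that there is a set of at most $C$ branching hyperplanes, none parallel to $\ker d\chi(p_0)$, with the following property. For every $p\in E\cap B(p_0,\rho)$, the points $p$ and $\Phi_\rho(p)$ lie strictly on opposite sides of one of them.

Let $H$ be one of these hyperplanes. Use Lemma~\ref{branch} to bend the standard flat along $H$, and let $z'_i$ be the cycle of its image. Near $p_0$, the cycle $z'_i$ coincides with $z_i$ on one side of $H$, and is far from $z_i$ on the other side. So a gallery of valence $2$ in $z_i$ that crosses $H$ leaves $z'_i$ at a place converging to a point of $H$. By Lemma~\ref{exit}, this point belongs to the set $U$ associated to $(z'_i)$. By Lemma~\ref{finite} applied to $(z'_i)$, the function $\chi$ takes at most $C$ values at such points.

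Thus every curve $(\Phi_tp)_{0\le t\le\rho}$ with $p\in E\cap B(p_0,\rho)$ meets a union of at most $C$ sets of the form $H\cap\{\chi=\mathrm{const}\}$. In $B(p_0,C\rho)$, each of these sets lies within $o(\rho)$ of an affine subspace of codimension $2$. Given $\eps>0$, their union is therefore covered by $C\eps^{2-n}$ balls of radius $\eps\rho$ when $\rho$ is small. Flowing back, we cover $E\cap B(p_0,\rho)$ by $C\eps^{1-n}$ balls of radius $C\eps\rho$. So its measure is at most $C\eps\rho^n$, which contradicts the choice of $p_0$.
\end{proof}

\section{Finding a primitive class}\label{s-find}

\begin{prop}\label{find}
For every primitive class $a$, there are a standard flat $F$ with axis $a$ and a primitive class $a'$ such that $z(fF)\subseteq K_{a'}$.
\end{prop}

\subsection{Random flats}

Let $P=\bbZ\times V^{n-1}$ be as in Section~\ref{s-flats}. Let $P^+$ be the submonoid where all coordinates in $V$ are positive words in $a,\bar a$. View $f$ as a map $G\to G$. We consider the pointwise limits $q:P^+\to G$ of maps $p\mapsto\gamma f(p'p)$, with $\gamma\in G$ and $p'\in P^+$. By Lemma~\ref{product}, they are uniform quasi-isometric embeddings.

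Say that $q$ is \emph{carried} by a free factor $B$ if its image lies within $C_0$ of $K_B$, where $C_0$ is the constant of Lemma~\ref{support} for the images of flats of $P$. Let $r$ be the smallest rank of a free factor, possibly $F_N$, that carries some $q$.

Let $\calx$ be the space of triples $(q,B,S_\infty)$, where $q(1)=1$, the factor $B$ has rank $r$ and carries $q$, and $S_\infty$ lies in the compactified Outer space of $B$ (a point if $r=1$). Only finitely many factors occur, so $\calx$ is compact and metrizable. An element $p\in P^+$ acts continuously on $\calx$: replace $q$ by $q(p\,\cdot)$, and translate the triple by $q(p)^{-1}$.

By the Markov--Kakutani theorem, some probability measure on $\calx$ is invariant under the vertical factor and stationary for each of the other factors, with the letters $a,\bar a$ chosen uniformly. Take its product with $n-1$ independent sequences of uniform letters. The vertical translation, and the maps that apply and erase the first letter of a sequence, commute and preserve this measure. Let $\Omega$ be the natural extension of this system, with its measure-preserving action of $\bbZ^n$.

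A point $\omega\in\Omega$ gives $n-1$ bi-infinite words, and hence a flat $p:\bbZ^n\to P$ through the identity. It also gives $B$, $S_\infty$ and a quasi-isometric embedding $q$, now defined on $P_\omega=\bigcup_mp(m)P^+$. The letters of nonnegative index are independent of the \emph{past}, by which we mean the remaining letters together with $q$, $B$ and $S_\infty$. We let
\[q_\omega=q\circ p,\qquad z=z(q_\omega).\]
By Corollary~\ref{morse} we have $z\subseteq K_B$. Shifting $\omega$ by $m$ translates all these data by $q_\omega(m)^{-1}$.

A random subset of $\bbZ^n$, or a random function on $\bbZ^n$, is \emph{stationary} if it depends measurably and equivariantly on $\omega$. We will use the following consequences of the ergodic theorem, which hold almost surely.
\begin{itemize}
\item[(E1)] A stationary set has a density, which is positive if the set is nonempty. It is the limit of the proportion of the set in $R\cdot\mathcal B$ as $R\to\infty$, for every box $\mathcal B\subseteq\bbR^n$.
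\item[(E2)] A stationary Lipschitz function is $o(|m|)$. Indeed, one of its sublevel sets has positive density, so comes $o(|m|)$-close to every $m$.
\item[(E3)] Let $M_1\subseteq M_2\subseteq\cdots$ be stationary sets with union $\bbZ^n$. For every $\eta>0$ there is $j$ such that the following holds for all $\eps,C>0$ and all large $R$. Every lattice path in $B(0,CR)$ has a translate, by a vector of norm at most $\eps R$, with at most a proportion $\eta$ of its vertices outside $M_j$. This follows by averaging over the translates.
\end{itemize}

\subsection{Factors of rank at least three}

\begin{lemma}\label{rank3}
We have $r\le2$.
\end{lemma}

\begin{proof}
Assume that $r\ge3$.

\emph{Step 1: the tree $S_\infty$ is almost surely arational.} If it is not, (F5) provides finitely many proper free factors $B'$ of $B$. The function $\max_{B'}d(q_\omega(m),K_{B'})$ is stationary and Lipschitz. By (E2) and Corollary~\ref{morse}, we have $z\subseteq K_{B'}$, so $q_\omega$ stays within $C_0$ of $K_{B'}$. These factors only depend on the past, and given the past, each point of $P^+$ lies on the flat $p$ with positive probability. So $B'$ carries $q$. If this happens with positive probability, it contradicts the minimality of $r$.

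Choose increasing compact sets $\calx_j\subseteq\calx$, made of triples with $S_\infty$ arational, whose union has full measure. Let $M_j$ be the set of $m$ such that the triple obtained by shifting $\omega$ by $m$ lies in $\calx_j$. We call the vertices $\pi q_\omega(m)\in K(B)$ with $m\in M_j$ \emph{$j$-good}.

\emph{Step 2: a ball of radius $R\ge1$ in $\bbZ^n$ gives at most $C_jR$ $j$-good vertices.} Shadows are now taken in the free factor graph of $B$. Each $j$-good vertex is close to some $\gamma\in\Out(B)$ such that $\gamma^{-1}S_\infty$ lies in a fixed compact set of arational trees. By Lemma~\ref{proper}, the number of $j$-good vertices whose shadow meets a ball of given radius is therefore bounded in terms of $j$ and this radius. So it is enough to show that the shadow of any finite subset of $z$ lies near boundedly many geodesics between its points.

Let $D$ be a large constant, and let $y_0$ be a point of this shadow. Choose $y_1,y_2,\dots$ successively, each as far as possible from $y_0$ among the points that are not within $D$ of the geodesics $[y_0,y_i]$ already chosen. Using Gromov products at $y_0$, let
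\[Z_i=\{y\ :\ (y\cdot y_i)<d(y_0,y_i)-D/2\}.\]
By hyperbolicity, the $Z_i$ are uniformly quasi-convex and have pairwise disjoint complements, and $d(y_i,Z_i)\ge D/2$.

Fix $i$. Let $Y_l\subseteq K_B$ be spanned by the vertices whose shadow comes within $c_l$ of $Z_i$. By Proposition~\ref{contraction}, Lemma~\ref{escape} applies for suitable constants $0=c_0<\dots<c_n$. We take $D$ much larger than $c_n$. Then for all large $\rho$, the cycle $z$ has a vertex at distance $\rho$ from $q_\omega(0)$ which is $c\rho$-far from $Y_0$. The vertices obtained in this way for the other indices lie in $Y_0$. So all these vertices are $c\rho$-separated. As $z$ is a quasi-flat, their number is bounded.

\emph{Step 3: the projection of $z$ has dimension at least two.} Let $\psi$ be an ultralimit of the maps $p\mapsto\pi q_\omega(Rp)$, with values in an asymptotic cone of $K(B)$. It is Lipschitz. By \cite{Kir94} it has a metric differential at some point $p_0$, that is, a seminorm $\nu$ such that
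\[d(\psi(p),\psi(p'))=\nu(p-p')+o(|p-p_0|+|p'-p_0|).\]
We claim that $\nu$ has rank at least $2$. This is clear if $B=F_N$. Otherwise, assume that its rank is at most $1$. Given $\eps$, for small $\rho$ the set $\psi(B(p_0,\rho))$ is covered by $C/\eps$ balls of radius $\eps\rho$. By (E1), the point $p_0$ is a limit of cells of minimal valence. Take the base cycle $\bar z$ through the projection $\beta$ of such a cell. By Lemma~\ref{lift}, the part of $\bar z$ in $B(\beta,c\rho R)$ is covered by $C/\eps$ balls of radius $2\eps\rho R$.

Some sphere about $\beta$, of radius between $c\rho R/4$ and $c\rho R/2$, meets only boundedly many of these balls. So the part of $\bar z$ inside this sphere has a boundary whose components have diameter at most $C\eps\rho R$. These components are cycles of dimension $2r-4>0$. For small $\eps$, Corollary~\ref{fill} fills them away from $\beta$. We obtain a nonzero finite top cycle of $K(B)$, which is impossible.

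\emph{Step 4: conclusion.} Take a plane through $p_0$ on which $\nu$ is a norm. Given $M$, choose $\rho$ small and take $M$ equally spaced parallel segments crossing a square of side $\rho$ at $p_0$ in this plane. Their images under $\psi$ are disjoint and have diameter at least $c\rho$, with $c$ independent of $M$. Approximate them by lattice paths, and apply (E3) with $\eta$ small compared to $c$. We get $j$, independent of $M$, and $M$ paths with disjoint projections, each containing at least $c'\rho R$ distinct $j$-good vertices. For $M$ large this contradicts Step~2.
\end{proof}

\subsection{Factors of rank two}

\begin{lemma}\label{rank2}
Almost surely, $z\subseteq K_{a'}$ for some primitive class $a'$.
\end{lemma}

\begin{proof}
We can assume that $r=2$. We work on the event where the conclusion fails, and reach a contradiction almost surely. The theta graphs and roses of $K(B)$ span the tree dual to the Farey triangulation. Top cycles of $K(B)$ are disjoint unions of lines in this tree. Let $k\ge2$ be the minimal valence in $z$.

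\emph{Step 1: all nonzero base cycles are equal to one line.} By Lemma~\ref{lift}, each end of a base cycle gives, for all large $\rho$, a cell of $z$ within $C\rho$ of $q_\omega(0)$ which projects at distance $\rho$ in the direction of this end. As $z$ is a quasi-flat, there are finitely many such ends in total.

If some of them are rational, they determine finitely many primitive classes $a'$. Then (E2) and Corollary~\ref{morse} give $z\subseteq K_{a'}$, which we have excluded. If there are three ends or more, consider the finite set of centers of triples of ends. The distance from $\pi q_\omega(m)$ to this set is sublinear by (E2), which contradicts Lemma~\ref{lift}. So there is a single line, with irrational ends. Let $(\beta_t)_{t\in\bbZ}$ be cells at its successive theta graphs. The forms $y(\beta_t;\cdot)$ do not depend on $t$.

Call $t$ a \emph{switch} if the line changes from turning left to turning right at $t$. Let $M_j$ be the set of $m$ such that $\pi q_\omega(m)$ lies within $j$ of a switch. By Lemma~\ref{lift}, there are lattice paths of length at most $C|t|$ whose projections go from near $\beta_0$ to near $\beta_t$. By (E3), the number of switches between $0$ and $t$ grows linearly in $|t|$. So the heights of the slopes at $\beta_t$ grow exponentially in $|t|$.

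\emph{Step 2: each slice is a single line.} A \emph{slice} is a nonzero function $e\mapsto y(\beta;e_1,\dots,e,\dots,e_k)$ on the edges of $S_\beta$, where all other arguments are fixed. It is a $1$-cycle, and hence a disjoint union of lines. We use the counting argument of \cite{BK89}. Fix $\rho$, and add to each slice all segments of length at most $\rho$ between two of its points. We get forests without leaves. Their edges give cells within $C\rho$ of $z$, and each cell arises boundedly many times.

In the part of these forests lying above a box of side $R$ in $\bbZ^n$, the number of branch points is at most the number of outgoing edges, which is $O(R^{n-1})$. By (E1) there are no branch points. This holds for every $\rho$, so each slice is connected.

\emph{Step 3: each slice is the axis of a commutator.} Identify $B$ with the fundamental group of a hyperbolic torus with one cusp. The tree $S_{\beta_t}$ is dual to an ideal triangulation $\Delta_t$ of $\mathbb H^2$. Consider a slice $\ell=y(\beta_0;\cdot\,,e_2,\dots,e_k)$, and assume that it is not the axis of a peripheral element. Then its two ends are distinct in $\partial\mathbb H^2$.

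The two ends of the base line are geodesic laminations that together fill the torus. So the geodesic joining the ends of $\ell$ has a compact segment $I$ that crosses one of them, say the forward one. The simple closed curves whose slopes occur in $\Delta_t$, divided by their heights, converge to this lamination up to a bounded factor. So by Step~1, the segment $I$ crosses their lifts at least $e^{ct}$ times for large $t$. Between two crossings it meets the arc of the same slope. Hence $I$ crosses exponentially many edges of $\Delta_t$.

Each of these edges is dual to an edge $e$ separating the ends of $\ell$, so $y(\beta_t;e,e_2,\dots,e_k)=1$. As in Lemma~\ref{lift}, this gives a cell of $z$ whose first attaching point is on $e$. This cell lies within $Ct+C'$ of $q_\omega(0)$: one moves the first attaching point by following, from $\Delta_0$ to $\Delta_t$, a triangle containing the crossing point. So $z$ has exponential growth, which is absurd.

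\emph{Step 4: conclusion.} Take a cell of valence $k$ in $z$. Sliding its first or its second attaching point along its slice gives two lines in $z$. Let $w_1,w_2$ be the peripheral elements with these axes. For $i=1,2$, consider the difference of $\tau^{w_i}$ between an end beyond $\eps_i$ and an end of $B$. It grows linearly along the $i$-th line and is bounded along the other. By Lemma~\ref{slow}, the four rays of these lines diverge linearly from each other.

We now show that these lines are asymptotically vertical. A \emph{sliding segment} is a sequence of types obtained by moving one attaching point along a peripheral axis. Given the past, there are $O(\rho)$ sliding segments of length at most $\rho$ starting within $C$ of $q_\omega(0)$. The endpoint of each is within $C$ of $q(p')$ for boundedly many $p'\in P_\omega$. If one coordinate of $p'$ in $V$ has exponent sum at least $\eps\rho$, then $p'$ lies on the flat $p$ with conditional probability at most $2^{-\eps\rho}$.

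By stationarity and the Borel--Cantelli lemma, the following holds for all large $\rho$. If a sliding segment of length at most $\rho$ joins a point near $q_\omega(m)$ to a point near $q_\omega(m')$, with $|m|\le C\rho$, then no horizontal coordinate of $m'-m$ exceeds $\eps\rho$. Segments can be reversed and $\eps$ is arbitrary. So each of the four rays stays sublinearly close to one of the two vertical directions of $\bbZ^n$. Two of them then fail to diverge linearly, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{find}]
Almost surely, each of the $n-1$ words has arbitrarily long runs of the letter $a$ at positive indices. So $p$ maps arbitrarily large boxes affinely into cosets of $A$ in $P$. These cosets are standard flats with axis $a$. On a finite set, $q$ coincides with a map $\gamma f(p'\,\cdot)$. By Lemmas~\ref{rank2} and~\ref{support}, some standard flat $F$ with axis $a$ is therefore such that a ball of radius $R_0$ in $z(fF)$ lies in some $K_{a'}$. Proposition~\ref{spread} concludes.
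\end{proof}

\section{End of the proof}\label{s-end}

By Proposition~\ref{find} and Corollary~\ref{spread2}, for each primitive class $a$ there is a class $f_*(a)$ such that $f(K_a)$ lies within $C$ of $K_{f_*(a)}$. The same holds for a coarse inverse of $f$. By Lemma~\ref{fixed}, if $K_a$ lies in a neighbourhood of $K_b$, then $a=b$. So $f_*$ is a well-defined permutation of the primitive classes, and $f(K_a)$ is at Hausdorff distance at most $C$ from $K_{f_*(a)}$.

\begin{prop}\label{flats}
The image of a standard flat $F$ with axis $a$ lies at bounded Hausdorff distance from a standard flat with axis $a'=f_*(a)$.
\end{prop}

\begin{proof}
Let $\sigma$ be a cell of minimal valence $k$ in $z(fF)\subseteq K_{a'}$. By Lemma~\ref{exit} we have $\Pi(\sigma)\subseteq z(fF)$. Let $\sigma_0\in\Pi(\sigma)$, and let $\Lambda$ be a line of $F$, in a coordinate direction, whose image passes near $\sigma_0$. We claim that $f(\Lambda)$ is uniformly close to $\Pi(\sigma)$. The claim implies that $\Pi(\sigma)$ is coarsely dense in $z(fF)$. Then $k-1=n$, so $\Pi(\sigma)$ is a standard flat.

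Choose a product $P$ containing $F$ in which $\Lambda$ is vertical. The images of all flats of $P$ have their cycles in $K_{a'}$, by Corollary~\ref{morse}. Assume that $Q$ is a flat of $P$ containing $\Lambda$, and that $\sigma_j\subseteq z(fQ)$ is a cell at bounded distance from $\sigma_0$ with $\Tw(\sigma_j)\subseteq\Tw(\sigma)$. We start with $Q=F$ and $j=0$.

Let $Q'$ be a flat of $P$ that agrees with $Q$ on a large bounded neighbourhood of $\Lambda$, and then branches off in both directions in every tree. Then $\sigma_j\subseteq z(fQ')$, and $z(fQ)\cap z(fQ')$ is uniformly close to $f(\Lambda)$.

If $\sigma_j$ has valence at least $3$, then $\Pi(\sigma_j)$ has dimension at least $2$. So a gallery of bounded length from $\sigma_j$ leaves one of the two cycles. Lemma~\ref{exit} gives a cell $\sigma_{j+1}$ of smaller valence in this cycle, and we continue with it. We eventually reach valence $2$. Then $\Pi(\sigma_j)$ lies in both cycles, by Lemma~\ref{exit}. Being a quasi-geodesic line, it is at bounded Hausdorff distance from $f(\Lambda)$. It is also close to $\Tw(\sigma_j)\sigma_0\subseteq\Pi(\sigma)$, which proves the claim.
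\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
Let $F$ be a standard flat with axis $a$, and let $F'$ be the standard flat close to $f(F)$. We use the notations of Section~\ref{s-flats}, with primes for $F'$. Recall that quasi-isometries preserve coarse intersections, and that the coarse intersection of two orbits of subgroups is an orbit of their intersection.

For distinct $x,y\in\calh$, let $A_{xy}$ be the hyperplane $\{v(x)=v(y)\}$ of $A$. We claim that $f$ sends it close to a hyperplane $A'_{x'y'}$.

If $y=x^{-1}$, then $A_{xy}$ is the coarse intersection of $F$ with $K_x$. Its image is thus close to the stabilizer of $f_*(x)$ in $A'$. By Lemma~\ref{fixed}, this is a hyperplane $A'_{x'y'}$ with $y'=x'^{-1}$.

Otherwise, $A_{xy}$ is the coarse intersection of $F$ with another standard flat with axis $a$. Its image is then close to $A'\cap A''$, where $A''\ne A'$ is the twist group of another standard flat with the same axis as $F'$. By Lemma~\ref{block}, the two flats have different blocks. So some block of the second meets two blocks of $F'$, and \eqref{step} shows that $A'\cap A''$ lies in some $A'_{x'y'}$. Both have rank $n-1$, which proves the claim.

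We obtain a bijection between the edges of the complete graphs on $\calh$ and on $\calh'$. It preserves the ranks of intersections of hyperplanes, so it is an isomorphism of cycle matroids. By Whitney's theorem \cite{Whi33}, it is induced by a bijection $\calh\to\calh'$, and this bijection respects pairs of inverse letters. So $f$ sends each $A_J$ close to some $A'_{J'}$, and the map $J\mapsto J'$ preserves inclusions and cardinalities.

A subgroup of $A$ fixes a primitive class $b$ if and only if its orbits stay near $K_b$. By Lemma~\ref{fixed}, the map $f_*$ therefore sends the primitive classes of $\grp{a,x_j\ (j\in J)}$ onto those of $\grp{a',x'_j\ (j\in J')}$. A free factor is determined by its set of primitive classes, and any two nested free factors are of this form for some $F$. Applying the same argument to a coarse inverse of $f$, we see that $f_*$ extends to an automorphism of $\FF$. By \cite[Theorem~1.2]{BB}, it is induced by some $\gamma\in G$.

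Replacing $f$ by $\gamma^{-1}f$, we can assume that $f_*$ is the identity. Let $R$ be a rose, with basis $(x_i)$. If $w$ is one of the classes $x_i$ or $x_ix_j^{\pm1}$, with $i\neq j$, then $R$ is uniformly close to $K_w$, and hence so is $f(R)$. All these classes thus have bounded length in $f(R)$. This leaves finitely many $G$-orbits of pairs $(R,f(R))$, so $d(R,f(R))$ is bounded in terms of $N$ and $L$.

Finally, a left translation at finite distance from the identity fixes every primitive class. So it acts trivially on $\FF$, and it is trivial by \cite{BB}. This proves Theorem~\ref{group}, and completes the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
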